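\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate]{label=\rm{(\arabic*)}, ref=(\arabic*)}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\size}{size}
\newcommand*{\Z}{\mathbf{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Distortion of subgroups of Thompson's group $F$]{On the distortion of finitely generated subgroups of Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Motivated by the membership problem for Thompson's group $F$, we show that $F$ has finitely generated subgroups whose distortion is not bounded by any polynomial. More precisely, we realise the distortion functions $2^n$, $2^{\sqrt n}$, and $n^{\alpha}$ for a set of exponents $\alpha$ that is dense in $[2,\infty)$. In the other direction, we prove that the distortion of every finitely generated solvable subgroup of $F$ is bounded by a polynomial. Both results come from the study of groups acting on trees.
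\end{abstract}

\maketitle

\section{Introduction}

\emph{Distortion} compares the two word metrics carried by a finitely generated subgroup of a finitely generated group, its own and the ambient one. It is the geometric counterpart of the \emph{membership problem}: when the ambient group has solvable word problem, membership in a subgroup is decidable exactly when the distortion of the subgroup is bounded by a computable function.

\emph{Thompson's group $F$} is the group of piecewise linear homeomorphisms of $[0,1]$ whose breakpoints are dyadic and whose slopes are powers of $2$. Many of its subgroups are undistorted, among them the abelian subgroups~\cite{GubaSapir99}, a natural copy of $\Z\wr\Z$~\cite{Cleary06}, and all finitely generated closed subgroups~\cite{GolanSapir}. Guba and Sapir showed in 1999 that for every $d$ there is a solvable subgroup of $F$ with distortion at least $n^d$~\cite{GubaSapir99}. Davis and Olshanskii later proved that the distortion functions of the infinite finitely generated subgroups of $\Z\wr\Z$ are exactly the integer powers of $n$~\cite{DavisOlshanskii11}. The problem of whether a subgroup of $F$ can be more than polynomially distorted goes back to~\cite{GubaSapir99} and has, to our knowledge, remained open. Riley found exponentially distorted subgroups in $\Z\wr(\Z\wr\Z)$ and in the wreath product of $\Z$ with a free group of rank two~\cite{Riley}, but these wreath products do not embed in $F$.

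\emph{Block subgroups} are the tool with which Francoeur, Grigorchuk, Leemann and Nagnibeda describe the finitely generated subgroups of certain branch groups~\cite{FGLN}. A diagonal block is a group that acts on finitely many disjoint subtrees, with injective projections of finite index. To find such blocks, they use the fact that a commutator is supported on the intersection of the supports of its two entries. Since the groups acting on the subtrees have trivial centre, this allows them to pull overlapping blocks apart. We consider subgroups of $F$ acting on trees of infinite valency, where the groups attached to the vertices are infinite cyclic. The analogues of blocks can now overlap, and for solvable subgroups we use a similar commutator argument.

In a tree of infinite depth, we can prescribe one block and let its translates overlap through all the levels. This solves the problem above.

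\begin{thm}[Theorem~\ref{thm:Examples}]\label{thm:A}
Each of the following is the distortion function of a finitely generated subgroup of $F$:
\begin{enumerate}
\item $2^n$,
\item $2^{\sqrt n}$,
\item $n^{1+\log_m q}$, for any integers $q\geq m\geq 2$.
\end{enumerate}
All these subgroups can be chosen isomorphic to a single $3$-generated elementary amenable group.
\end{thm}

The exponents in the last item are dense in $[2,\infty)$, and include irrational numbers such as $1+\log_2 3$. In a tree of finite depth, the commutator argument separates the blocks up to an error that is carried by the level above, and an induction on the level gives the opposite conclusion.

\begin{thm}[Theorem~\ref{thm:Solvable}]\label{thm:B}
The distortion of every finitely generated solvable subgroup of $F$ is bounded by a polynomial.
\end{thm}

In particular, membership in any given finitely generated solvable subgroup of $F$ is decidable (Corollary~\ref{cor:Membership}). Bleak, Brough and Hermiller solved the membership problem for a special class of solvable subgroups~\cite{BBH21}. We do not settle the membership problem for arbitrary subgroups of $F$.

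Several ingredients of the proofs come from earlier work. The group $B$ of Section~\ref{section:Gamma} is a version of the group studied by Brin~\cite{Brin05} and Navas~\cite{Navas04}. Doubling the value of a lamp at each step along a path is the mechanism behind Riley's examples~\cite{Riley}, and playing two growth rates against each other to get irrational exponents is an idea of Brady and Bridson~\cite{BradyBridson00}. The relation between solvable groups of piecewise linear maps and iterated wreath products is due to Navas~\cite{Navas04} and Bleak~\cite{Bleak08}; we prove the quantitative form that we need. Finally, the theorem of Davis and Olshanskii is used in the proof of Theorem~\ref{thm:B}.

\subsection*{Plan of the article}
Section~\ref{section:Preliminaries} fixes notation and states the two results that we quote. In Section~\ref{section:Gamma} we construct a subgroup $\Gamma$ of $F$ acting on a tree and estimate the lengths of its elements. Section~\ref{section:Overlapping} introduces subgroups of $\Gamma$ generated by overlapping blocks and proves Theorem~\ref{thm:A}. Section~\ref{section:Wreath} studies blocks in iterated wreath products, and the last section deduces Theorem~\ref{thm:B}.

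\section{Preliminaries on distortion and Thompson's group}\label{section:Preliminaries}

Groups act on the left. We write $|g|_G$ for the word length in a finitely generated group $G$. The letter $C$ denotes a constant and the letter $P$ a polynomial with non-negative coefficients. Both may depend on the groups and modules under consideration, but not on their elements, and may change from line to line.

\subsection{Distortion}

\begin{defn}
Let $H\leq G$ be finitely generated groups. The \emph{distortion function} of $H$ in $G$ is
\[\Delta_H(n)=\max\{|h|_H \mid h\in H,\ |h|_G\leq n\}.\]
We write $\varphi\preceq\psi$ if $\varphi(n)\leq C\psi(Cn)+Cn$ for all $n\geq 1$, and $\varphi\simeq\psi$ if $\varphi\preceq\psi\preceq\varphi$. Distortion functions are considered up to $\simeq$, which makes them independent of the generating sets.
\end{defn}

\begin{thm}[\cite{DavisOlshanskii11}, Theorem 1.2]\label{thm:DO}
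Let $V$ be a finitely generated abelian group. The distortion of every finitely generated subgroup of $V\wr\Z$ is bounded by a polynomial.
\end{thm}

We will use this theorem in the following form.

\begin{cor}\label{cor:DO}
Let $V$ be a finitely generated abelian group and let $I$ be a $\Z[s^{\pm1}]$-submodule of $V[s^{\pm 1}]$. There are $f_1,\dots,f_r\in I$ such that every element of $I$ of length at most $n$ in $V\wr\Z$ is a sum of at most $P(n)$ terms $\pm s^ef_i$ with $|e|\leq P(n)$.
\end{cor}
\begin{proof}
By Hilbert's basis theorem, $I$ has a finite generating set $f_1,\dots,f_r$. Apply Theorem~\ref{thm:DO} to $I\rtimes\langle s\rangle=\langle s,f_1,\dots,f_r\rangle$. A word of length $L$ in these generators that represents an element of $I$ expresses it as a sum of at most $L$ terms $\pm s^ef_i$ with $|e|\leq L$.
\end{proof}

\subsection{Thompson's group}

We refer to~\cite{CFP96} for background. A finite binary word $\omega$ determines the standard dyadic interval $[\omega]$ of numbers whose binary expansion can begin with $\omega$. For $g\in F$, we denote by $g_{[\omega]}$ the element that acts as $\omega\xi\mapsto\omega g(\xi)$ on $[\omega]$ and trivially elsewhere.

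Call $\omega$ \emph{singular} for $g$ if the restriction of $g$ to $[\omega]$ is not of the form $\omega\xi\mapsto\omega'\xi$. A prefix of a singular word is singular. The singular words are the carets of the domain tree in the reduced tree pair diagram of $g$, and we denote their number by $N(g)$.

\begin{prop}[see~\cite{BCS01}]\label{prop:Carets}
We have $N(g)\leq C|g|_F$ for all $g\in F$.
\end{prop}

In particular, if $|g|_F\leq n$, then the breakpoints of $g$ have denominators at most $2^{Cn}$. By the chain rule, its slopes lie between $2^{-Cn}$ and $2^{Cn}$.

Let $x\in F$ be given by $00\xi\mapsto 0\xi$, $01\xi\mapsto 10\xi$, $1\xi\mapsto 11\xi$. For $i\in\Z$, set
\[e(i)=1^{i+1}0\quad\text{if } i\geq 0,\qquad e(i)=0^{-i}1\quad\text{if } i<0.\]
The intervals $[e(i)]$ tile $(0,1)$, and $x(e(i)\xi)=e(i+1)\xi$ for all $i$.

\begin{rem}\label{rem:Translation}
For $1\leq j\leq k$, the image of $[0^j]$ under $x^k$ and the image of $[1^j]$ under $x^{-k}$ are proper subintervals of $[0,1]$ having $1/2$ in their interior. Hence they are not standard dyadic intervals.
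\end{rem}

\section{A subgroup of $F$ acting on a tree}\label{section:Gamma}

\subsection{The group $\Gamma$}

Let $\Z^*$ be the rooted tree of finite sequences of integers, with root $\epsilon$. The \emph{address} of a vertex is the binary word defined by
\[\langle\epsilon\rangle=01,\qquad \langle vi\rangle=\langle v\rangle\,1\,e(i).\]
Let $J_v=[\langle v\rangle]$. The right half of $J_v$ is tiled by the intervals $J_{vi}$, and we call its left half the \emph{lamp} of $v$. Put
\[z_v=x_{[\langle v\rangle 0]},\qquad y_v=x_{[\langle v\rangle 1]},\qquad z=z_\epsilon,\qquad y=y_\epsilon.\]
Let $t\in F$ be given by the prefix replacements
\[0000\mapsto 00,\quad 0001\mapsto 010,\quad 001\mapsto 0110,\quad 01\mapsto 01110,\quad 10\mapsto 01111,\quad 11\mapsto 1.\]
Since $\langle 0\rangle=01110$, we have $t(\langle v\rangle\xi)=\langle 0v\rangle\xi$, and therefore
\begin{equation}\label{eq:Conjugation}
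(y^it)\,y_v\,(y^it)^{-1}=y_{iv},\qquad (y^it)\,z_v\,(y^it)^{-1}=z_{iv}.
\end{equation}
Moreover, $t^{-l}J_\epsilon=[4^{-l-1},1-2^{-l-1}]$ for $l\geq 0$.

\begin{defn}
We set $\Gamma=\langle t,y,z\rangle$, $B=\langle t,y\rangle$ and $R=\langle y_v,z_v\mid v\in\Z^*\rangle$.
\end{defn}

By~\eqref{eq:Conjugation}, $R\leq\Gamma$ and $tRt^{-1}\leq R$. Thus $\Gamma$ is the extension of the increasing union $\bigcup_{l\geq0}t^{-l}Rt^l$ by $\langle t\rangle$. The same holds for $B$, with $\langle y_v\mid v\in\Z^*\rangle$ in place of $R$.

Every $g\in R$ permutes the intervals $J_v$, and so acts on $\Z^*$. There are finitely supported functions $\beta,b\colon\Z^*\to\Z$, which we call the \emph{portrait} of $g$, such that
\[g(vi)=g(v)(i+\beta(v)),\qquad g(\langle v\rangle 0\xi)=\langle g(v)\rangle\,0\,x^{b(v)}(\xi).\]
Indeed, this is true for the generators and is preserved under products. The portrait determines $g$, because the lamps are dense in $J_\epsilon$. It follows that finitely generated subgroups of $R$ are solvable, so $\Gamma$ is elementary amenable.

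Let $X$ be the set of all intervals $t^{-l}J_v$ with $l\geq0$ and $v\in\Z^*$. We identify $v$ with $J_v$, so that $X$ is a tree extending $\Z^*$ upwards. Every $u\in X$ has a parent $\pi(u)$ and children $ui$ for $i\in\Z$, and we write $\sigma(ui)=u(i+1)$. The group $B$ acts transitively on $X$ and commutes with $\pi$ and $\sigma$.

For $u=t^{-l}J_v$, let $z_u=t^{-l}z_vt^l$. These elements have disjoint supports, and $gz_ug^{-1}=z_{g(u)}$ for $g\in\{t,y\}$. They therefore generate a normal subgroup $M$ of $\Gamma$ isomorphic to the permutation module $\Z[X]$, which we write additively. An element of $M\cap B$ is conjugate under a power of $t$ to an element of $R$ with both $\beta=0$ and $b=0$. Hence
\[\Gamma=M\rtimes B.\]
We view elements of $M$ as finitely supported functions on $X$, with $\ell^1$-norm $\|\cdot\|_1$.

\subsection{Lengths of elements}

\begin{defn}
Let $g\in R$ have portrait $(\beta,b)$. The \emph{hull} $D(g)$ is the smallest subset of $\Z^*$ that contains $\epsilon$ and the supports of $\beta$ and $b$, and that contains, together with any vertex $vi$, the vertex $v$ and all $vi'$ with $i'$ between $0$ and $i$. We set
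\[\size(g)=|D(g)|+\|\beta\|_1+\|b\|_1.\]
\end{defn}

\begin{lemma}\label{lemma:Length}
For $g\in R$, we have $|g|_\Gamma\leq 4\size(g)$ and $\size(g)\leq 2N(g)+1$. If $b=0$, then $g\in B$ and $|g|_B\leq4\size(g)$.
\end{lemma}
\begin{proof}
Let $[i_-,i_+]$ be the interval of integers $i$ with $i\in D(g)$, and let $g_i$ be the element with portrait $v\mapsto(\beta(iv),b(iv))$. Then
\[g=y^{\beta(\epsilon)}z^{b(\epsilon)}\prod_{i=i_-}^{i_+}y^i\,t\,g_i\,t^{-1}y^{-i}.\]
After cancellation, the product contains at most four letters $t^{\pm1}$ or $y^{\pm1}$ for each index $i$, besides the $g_i$. Applying this formula recursively gives a word of length at most $4|D(g)|+\|\beta\|_1+\|b\|_1$, which avoids $z$ if $b=0$.

By Remark~\ref{rem:Translation}, each vertex $v$ gives $|b(v)|$ singular words of the form $\langle v\rangle0\,0^j$ or $\langle v\rangle0\,1^j$, and $|\beta(v)|$ singular words of the form $\langle v\rangle1\,0^j$ or $\langle v\rangle1\,1^j$. The longest address that is a prefix of any of these words is $\langle v\rangle$, so they are all distinct. Thus $\|\beta\|_1+\|b\|_1\leq N(g)$.

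To a vertex $vi\in D(g)$, associate the word $\langle v\rangle1\,1^i$ if $i\geq0$ and the word $\langle v\rangle1\,0^{-i}$ if $i<0$. These words are distinct. By the definition of the hull, each is a prefix of the address of a vertex in the support of the portrait, and so is singular. Thus $|D(g)|\leq N(g)+1$.
\end{proof}

\begin{lemma}\label{lemma:IntoR}
Let $g\in\Gamma$ with $|g|_F\leq n$. Then $g=t^jrt^l$ with $r\in R$ and with $|j|$, $|l|$ and $\size(r)$ all at most $Cn$.
\end{lemma}
\begin{proof}
Write $g=t^kg'$ with $g'\in t^{-L}Rt^L$. The slope of $g$ at $0$ is $4^k$, so $|k|\leq Cn$ and $|g'|_F\leq Cn$. The element $g'$ is trivial near $0$ and $1$, and its breakpoints have denominators at most $2^{Cn}$. It is therefore supported in $t^{-l}J_\epsilon$ for some $0\leq l\leq Cn$, and we may assume that $L\geq l$.

Now $t^Lg't^{-L}\in R$ is supported in $J_{0^{L-l}}$. Its portrait must then vanish outside the subtree rooted at $0^{L-l}$, so it belongs to $t^{L-l}Rt^{l-L}$. Hence $r=t^lg't^{-l}$ lies in $R$, and $g=t^{k-l}rt^l$. Since $|r|_F\leq Cn$, Proposition~\ref{prop:Carets} and Lemma~\ref{lemma:Length} give $\size(r)\leq Cn$.
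\end{proof}

\section{Subgroups generated by overlapping blocks}\label{section:Overlapping}

\subsection{The subgroups $H_{f,q}$}

Extend $\sigma$ and $\pi$ linearly to $M$, so that $\sigma(z_u)=z_{\sigma(u)}$ and $\pi(z_u)=z_{\pi(u)}$. They are endomorphisms of the $B$-module $M$.

\begin{defn}
Let $q\geq1$ be an integer and let $f\in\Z[s]$ satisfy $f(0)f(1)\neq0$. We set $\Phi=f(\sigma)-q\pi$ and
\[H_{f,q}=\Phi(M)\rtimes B=\langle t,y,\Phi(z)\rangle.\]
\end{defn}

The cyclic group generated by $\Phi(z)$ is supported on the lamps of a vertex and of some of its children, and projects injectively onto a subgroup of finite index in each of these lamp groups. It is thus the analogue of a diagonal block subgroup in the sense of~\cite[Definition 5.1]{FGLN}. Its conjugates overlap from each level to the next.

For $a\in M$ and $u\in X$, let $a_u=\sum_i a(ui)s^i\in\Z[s^{\pm1}]$. Throughout this section, we write
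\[b=\Phi(a),\qquad c=f(\sigma)a.\]
Then $c_u=fa_u$, and for every $v\in X$,
\begin{equation}\label{eq:Recursion}
c(v)=b(v)+q\,a_v(1)=b(v)+\frac{q}{f(1)}\sum_{i\in\Z}c(vi).
\end{equation}

\begin{lemma}\label{lemma:Support}
The map $\Phi$ is injective. If $b$ is supported in $\Z^*$, then $a$ and $c$ are supported in $D(b)$.
\end{lemma}
\begin{proof}
If $c(v)\neq0$, then by~\eqref{eq:Recursion} either $b(v)\neq0$ or $c$ is non-zero at a child of $v$. As $c$ has finite support, $b$ is non-zero at $v$ or at a descendant of $v$. In particular, $b=0$ implies $c=0$, and hence $a=0$.

Suppose that $b$ is supported in $\Z^*$. By the above, $c$ is supported on $D(b)$ and on the ancestors of $\epsilon$. If $u$ is $\epsilon$ or one of its ancestors, then~\eqref{eq:Recursion} gives $c(\pi(u))=q\,c(u)/f(1)$. Since $c$ has finite support, it vanishes at all these vertices. Finally, $f(0)\neq0$, so the exponents occurring in $a_u$ lie between the least and the greatest exponent occurring in $c_u$. Hence $a$ is supported in $D(b)$ too.
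\end{proof}

It follows that $\Phi$ extends, by the identity on $B$, to an isomorphism $\Gamma\to H_{f,q}$. We use the generating set $\{t,y,\Phi(z)\}$ of $H=H_{f,q}$, so that $|\Phi(a)|_H=|a|_\Gamma$.

\begin{prop}\label{prop:Reduction}
The distortion function of $H_{f,q}$ in $F$ is equivalent to
\[\delta(n)=\max\{\|a\|_1\mid \Phi(a)\text{ is supported in }\Z^*\text{ and }\size(\Phi(a))\leq n\}.\]
\end{prop}
\begin{proof}
Each letter of a word in $t,y,z$ changes the $M$-coordinate by at most $1$ in norm. Hence $|\Phi(a)|_H=|a|_\Gamma\geq\|a\|_1$. On the other hand, $|\Phi(a)|_F\leq C\size(\Phi(a))$ by Lemma~\ref{lemma:Length}. This gives $\delta\preceq\Delta_H$.

Conversely, let $h\in H$ with $|h|_F\leq n$, and write $h=t^jrt^l$ as in Lemma~\ref{lemma:IntoR}. If $(\beta,b)$ is the portrait of $r$, then $r=r'b$, where $r'$ has portrait $(\beta,0)$. We have $r'\in B$ and $|r'|_H\leq Cn$ by Lemma~\ref{lemma:Length}. Consequently $b\in H\cap M$, say $b=\Phi(a)$, and $\size(b)\leq Cn$. Lemmas~\ref{lemma:Length} and~\ref{lemma:Support} give
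\[|b|_H=|a|_\Gamma\leq4(|D(b)|+\|a\|_1)\leq Cn+4\delta(Cn).\qedhere\]
\end{proof}

\subsection{Three choices of block}

In the upper bounds below, $b=\Phi(a)$ is supported in $\Z^*$, $\size(b)\leq n$ and $D=D(b)$. For $v\in D$, let $\nu(v)$ be the sum of $1+|b(w)|$ over all $w\in D$ in the subtree rooted at $v$. Thus $\nu(v)\leq\nu(\epsilon)\leq n$.

\begin{lemma}\label{lemma:Crude}
If $q=2$ and $f(1)=1$, then $|c(v)|\leq2^{\nu(v)}$ for all $v\in D$.
\end{lemma}
\begin{proof}
We have $2^k+2^l\leq2^{k+l}$ for $k,l\geq1$. Let $S$ be the sum of $\nu$ over the children of $v$ in $D$. By induction and~\eqref{eq:Recursion}, $|c(v)|\leq|b(v)|+2^{1+S}\leq2^{1+S+|b(v)|}$.
\end{proof}

\begin{prop}\label{prop:Exponential}
If $f=1$ and $q=2$, then $\delta(n)\simeq2^n$.
\end{prop}
\begin{proof}
Here $a=c$, so $\|a\|_1\leq n2^n$ by Lemma~\ref{lemma:Crude}. For the lower bound, take
\[a=\sum_{j=0}^d2^{d-j}(z_{00^j}-z_{10^j}).\]
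The sum $\Phi(a)$ telescopes to $z_{00^d}-z_{10^d}$, which has size $2d+5$, whereas $\|a\|_1\geq2^d$.
\end{proof}

With the next block, a large value at a vertex must spread over at least $m$ of its children.

\begin{prop}\label{prop:Power}
If $f=1+s+\dots+s^{m-1}$ and $q\geq m\geq2$, then $\delta(n)\simeq n^{1+\alpha}$, where $\alpha=\log_mq$.
\end{prop}
\begin{proof}
Let $S(v)$ be the sum of $|b|$ over the subtree rooted at $v$. We claim that $|c(v)|\leq S(v)^\alpha$. This holds outside $D$, and we argue by induction from the leaves of $D$. Since $c_v=fa_v$, for every residue class $\rho$ modulo $m$ we have
\[\sum_{i\in\rho}c(vi)=a_v(1).\]
Let $S'=\sum_iS(vi)$, and choose $\rho$ such that $\sum_{i\in\rho}S(vi)\leq S'/m$. As $\alpha\geq1$, the induction hypothesis gives $|a_v(1)|\leq(S'/m)^\alpha=(S')^\alpha/q$. Since $b(v)$ is an integer, \eqref{eq:Recursion} now gives
\[|c(v)|\leq|b(v)|+(S')^\alpha\leq(|b(v)|+S')^\alpha=S(v)^\alpha,\]
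as claimed.

It follows that $\|c_u\|_1\leq n^\alpha$ for all $u$. The identity $(1-s^m)a_u=(1-s)c_u$ shows that every coefficient of $a_u$ is at most $2\|c_u\|_1$ in absolute value. The support of $a$ has at most $n$ elements by Lemma~\ref{lemma:Support}, so $\|a\|_1\leq2n^{1+\alpha}$.

For the lower bound, let $A=\{0,\dots,m-1\}$ and, for $v\in\Z^*$, put
\[L(v)=\sum_{w\in A^d}z_{vw},\qquad Q(v)=\sum_{j=0}^{d-1}\ \sum_{w\in A^j}q^{d-1-j}z_{vw0}.\]
Since $\Phi(z_{u0})=\sum_{i\in A}z_{ui}-qz_u$, we have $\Phi(Q(v))=L(v)-q^dz_v$. Let $k=m^d$, and consider the following element, supported on the children of $\epsilon$:
\[a'=q^d\sum_{i=0}^{k-1}(z_{mi}-z_{mi+1}).\]
Here and in the next formula, the integers $mi$, $mi+1$ and $mk$ denote vertices of the first level. We have $\pi(a')=0$ and $\Phi(a')=q^d(z_0-z_{mk})$. Thus $a=a'+Q(0)-Q(mk)$ satisfies
\[\Phi(a)=L(0)-L(mk).\]
This element has size at most $Cm^d$. As $Q(0)$ and $Q(mk)$ vanish on the first level, $\|a\|_1\geq\|a'\|_1\geq m^dq^d=(m^d)^{1+\alpha}$.
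\end{proof}

With our last block, a large value can be passed on to a single child, but only at a cost proportional to its logarithm.

\begin{prop}\label{prop:Stretched}
If $f=2-s$ and $q=2$, then $\delta(n)\simeq2^{\sqrt n}$.
\end{prop}
\begin{proof}
If $v\in D$ has children in $D$, choose one of them, $v'$, with $\nu(v')$ maximal. Call it \emph{heavy} and call the others \emph{light}, and put $\lambda(v)=\nu(v)-\nu(v')$. If $v$ is a leaf of $D$, put $\lambda(v)=\nu(v)$. We first show that
\begin{equation}\label{eq:Light}
|c(v)|\leq16^{\lambda(v)}.
\end{equation}
At a leaf, $c(v)=b(v)$ and this is clear. Otherwise, write $\lambda=\lambda(v)$. The children of $v$ in $D$ are indexed by an interval of at most $\lambda$ integers. By Lemma~\ref{lemma:Crude}, the sum of $|c|$ over the light children is at most $2^\lambda$. Since $f(2)=0$, we have $\sum_ic(vi)2^i=0$, and therefore $|c(v')|\leq4^\lambda$. By~\eqref{eq:Recursion}, $|c(v)|\leq\lambda+2\cdot4^\lambda+2\cdot2^\lambda\leq16^\lambda$.

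We now prove, by induction on $k=\nu(v)$, that $|c(v)|\leq2^{24\sqrt k}$. Let $v=v_0,v_1,\dots$ be the path that follows heavy children down to a leaf, so that $\sum_i\lambda(v_i)=k$. Let $j$ be the first index such that $\lambda(v_j)\leq\sqrt k$ or $v_j$ is a leaf. Then $j\leq\sqrt k$. We also have $|c(v_j)|\leq16^{\sqrt k}$, by~\eqref{eq:Light} in the first case and because $|c(v_j)|\leq k\leq16^{\sqrt k}$ in the second.

A light child $w$ of any $v_i$ has $\nu(w)\leq k/2$, so by induction $|c(w)|\leq K=2^{17\sqrt k}$. Each $v_i$ has at most $k$ light children and $|b(v_i)|\leq k$. Hence~\eqref{eq:Recursion} gives $|c(v_i)|\leq2|c(v_{i+1})|+3kK$ for $i<j$, and
\[|c(v)|\leq2^j\bigl(16^{\sqrt k}+3kK\bigr)\leq2^{\sqrt k}\cdot4\cdot16^{\sqrt k}K\leq2^{24\sqrt k}.\]
The power series $1/(2-s)$ has $\ell^1$-norm $1$, so $\|a\|_1\leq\|c\|_1\leq n2^{24\sqrt n}$.

For the lower bound, let $A_j(v)=\sum_{i=0}^{j-1}2^{j-1-i}z_{vi}$. Then
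\[\Phi(A_j(v))=2^jz_{v0}-z_{vj}+2z_v-2^{j+1}z_v.\]
Define $Q_1(v)=0$, $E_1(v)=2z_v$ and
\[Q_{j+1}(v)=A_j(v)+Q_j(v0),\qquad E_{j+1}(v)=E_j(v0)-z_{vj}+2z_v.\]
By induction, $\Phi(Q_d(v))=E_d(v)-2^dz_v$, and $Q_d(v)$ is supported strictly below $v$. The element
\[a=2^d(z_0-z_1)+2Q_d(0)-3Q_d(1)+Q_d(2)\]
therefore satisfies $\|a\|_1\geq2^d$ and $\Phi(a)=2E_d(0)-3E_d(1)+E_d(2)$. The hull of $\Phi(a)$ has at most $Cd$ vertices on each of at most $d+1$ levels, and its norm is at most $Cd$. Thus $\size(\Phi(a))\leq Cd^2$.
\end{proof}

Together with Proposition~\ref{prop:Reduction}, the last three propositions prove Theorem~\ref{thm:A}.

\begin{thm}\label{thm:Examples}
The subgroups $H_{f,q}\leq F$ are all isomorphic to the $3$-generated elementary amenable group $\Gamma$. The distortion function of $H_{f,q}$ in $F$ is
\begin{enumerate}
\item $2^n$ if $f=1$ and $q=2$,
\item $2^{\sqrt n}$ if $f=2-s$ and $q=2$,
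\item $n^{1+\log_mq}$ if $f=1+s+\dots+s^{m-1}$ and $q\geq m\geq2$.
\end{enumerate}
\end{thm}

\section{Blocks in iterated wreath products}\label{section:Wreath}

We now turn to trees of finite depth. Let $W_d$ be the group of permutations $g$ of $\bigcup_{j\leq d}\Z^j$ that fix $\epsilon$ and satisfy
\[g(ui)=g(u)(i+g[u])\]
for some finitely supported integer-valued function $u\mapsto g[u]$ on $\bigcup_{j<d}\Z^j$. We have $(gh)[u]=g[hu]+h[u]$. The group $W_0$ is trivial, $W_{d+1}=W_d\wr\Z$, and $W_d$ preserves the lexicographic order on every level.

For a vertex $u=u_1\cdots u_j$, let $|u|=1+\sum_i|u_i|$. Let $V$ be a finitely generated abelian group with a word norm, and let $Y$ be a set of vertices. For an element $m$ of the group $V[Y]$ of finitely supported functions $Y\to V$, put
\[\|m\|=\sum_{m(u)\neq0}(|m(u)|+|u|).\]
For $g\in W_d$, let $\|g\|$ be the norm of the function $u\mapsto g[u]$.

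For the rest of this section, $H$ is a finitely generated subgroup of $W_d$. We denote by $\St_H(u)$ the stabiliser of a vertex and by $\St_H(Y)$ the pointwise stabiliser of a set. The following estimates, for $h\in H$ and $g,g'\in W_d$, are immediate from the definitions:
\begin{equation}\label{eq:Estimates}
\begin{gathered}
|hu|\leq|u|+C|h|_H,\qquad\|hm\|\leq\|m\|(1+C|h|_H),\\
\|h\|\leq C|h|_H^2,\qquad\|gg'\|\leq\|g'\|+\|g\|(1+\|g'\|).
\end{gathered}
\end{equation}

For $w\in\Z^j$ with $j<d$, the set $\{h[w]\mid h\in\St_H(w)\}$ is a subgroup $k_w\Z$ of $\Z$, with $k_w\geq0$ constant along the orbit of $w$. The children of $w$ in any one $H$-orbit form a coset of $k_w\Z$, if there are any. For an orbit $Y\neq\{\epsilon\}$, we denote by $Y^-$ the orbit formed by the parents of its elements.

\begin{lemma}\label{lemma:Transport}
Let $Y$ be the $H$-orbit of a vertex $u_0$. For every $u\in Y$, there is $h\in H$ with $hu_0=u$ and $|h|_H\leq P(|u|)$.
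\end{lemma}
\begin{proof}
We argue by induction on the level, the root being trivial. Let $w_0$ be the parent of $u_0$, and fix $g\in\St_H(w_0)$ with $g[w_0]=k_{w_0}$. By induction, some $h$ of length at most $P(|u|)$ maps $w_0$ to the parent of $u$. Then $h^{-1}u=g^eu_0$ for some $e$ with $|e|\leq|h^{-1}u|+|u_0|$. By~\eqref{eq:Estimates}, the element $hg^e$ is as required.
\end{proof}

\subsection{Isolating a vertex}

Our aim is to find two elements whose supports on an orbit meet in a single vertex. We first show that nothing is lost by passing to the pointwise stabiliser of the orbit.

\begin{lemma}\label{lemma:Cocycle}
Let $Y$ be an $H$-orbit and let $\kappa\colon H\times Y\to\Z$ satisfy $\kappa(gh,u)=\kappa(g,hu)+\kappa(h,u)$. Suppose that $\kappa(h,\cdot)$ is finitely supported for every $h\in H$. Then $\kappa(\St_H(u),u)=\kappa(\St_H(Y),u)$ for every $u\in Y$.
\end{lemma}
\begin{proof}
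We use induction on the level of $Y$. There is nothing to prove at the root. Let $w$ be the parent of $u$. If $k_w=0$, then the parent map $Y\to Y^-$ is an equivariant bijection and the induction hypothesis applies.

Suppose that $k_w\neq0$. Applying the induction hypothesis to $Y^-$ and to $(g,v)\mapsto g[v]$, we find $a\in\St_H(Y^-)$ with $a[w]\neq0$. Let $h\in\St_H(u)$, so that $h$ fixes every child of $w$. The commutator $h'=ha^{-l}h^{-1}a^l$ fixes $u$ and lies in the normal subgroup $\St_H(Y^-)$. Moreover,
\[\kappa(h',u)=\kappa(h,u)+\kappa(h^{-1},a^lu),\]
and the last term vanishes for large $l$. Repeating this construction with $h'$ in place of $h$ gives an element $h''$ with $\kappa(h'',u)=\kappa(h,u)$ that is a commutator of two elements of $\St_H(Y^-)$. This group acts on $Y$ through an abelian quotient, so $h''\in\St_H(Y)$.
\end{proof}

\begin{prop}\label{prop:Isolation}
Let $Y$ be an $H$-orbit of level less than $d$ and let $w\in Y$ satisfy $k=k_w\neq0$. There are $a_1,a_2\in\St_H(Y)$ with $a_1[w]=a_2[w]=k$ such that $a_1[v]\,a_2[v]=0$ for every $v\in Y\setminus\{w\}$.
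\end{prop}
\begin{proof}
The functions $v\mapsto a[v]/k$, for $a\in\St_H(Y)$, form an $H$-invariant subgroup $A$ of $\Z[Y]$. By Lemma~\ref{lemma:Cocycle}, some $\theta\in A$ has $\theta(w)=1$.

We claim that the restriction $A\to\Z^{Y_0}$ is onto for every finite $Y_0\subseteq Y$. Otherwise, there are a prime $p$ and a non-zero function $\psi\colon Y_0\to\Z/p\Z$ such that $\sum_v\psi(v)\theta'(v)=0$ for all $\theta'\in A$. Choose $h\in H$ mapping the greatest vertex at which $\theta$ is non-zero modulo $p$ to the least vertex at which $\psi$ is non-zero. Since $h$ preserves the order, the sum for $\theta'=h\theta$ has exactly one non-zero term, a contradiction.

Let $a_1$ correspond to $\theta$. By the claim, some element of $A$ takes the value $1$ at $w$ and vanishes on the rest of the support of $\theta$, and we let $a_2$ correspond to it.
\end{proof}

\subsection{Submodules of permutation modules}

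Let $Y$ be a union of $H$-orbits of one level. We regard $V[Y]$ as an $H$-module, with trivial action on $V$.

\begin{defn}
A submodule $U\leq V[Y]$ is \emph{tame} if there is a finite set $S\subseteq U$ such that every $m\in U$ is a sum of at most $P(\|m\|)$ terms $\pm hm'$ with $m'\in S$, $h\in H$ and $|h|_H\leq P(\|m\|)$.
\end{defn}

\begin{lemma}\label{lemma:Extension}
Let $\theta\colon U\to V'[Y']$ be a homomorphism of $H$-modules with $\|\theta(m)\|\leq P(\|m\|)$. If $\theta(U)$ and $\ker\theta$ are tame, then so is $U$.
\end{lemma}
\begin{proof}
Lift to $U$ the finite set that witnesses the tameness of $\theta(U)$. Given $m\in U$, write $\theta(m)$ as a short sum and lift it term by term. The difference between $m$ and this lift lies in $\ker\theta$, and has norm at most $P(\|m\|)$ by~\eqref{eq:Estimates}.
\end{proof}

\begin{prop}\label{prop:Tame}
Let $Y$ be a finite union of $H$-orbits of one level and let $V$ be a finitely generated abelian group. Every submodule $U\leq V[Y]$ is tame.
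\end{prop}
\begin{proof}
We argue by induction on the level, for all $V$ simultaneously. At the root, the statement says that subgroups of $V$ are finitely generated and undistorted. For the inductive step, Lemma~\ref{lemma:Extension} applied to coordinate projections allows us to assume that $Y$ is a single orbit. Fix $w_0\in Y^-$ and let $k=k_{w_0}$. If $k=0$, the parent map induces an isomorphism $V[Y]\to V[Y^-]$ that does not increase norms, and Lemma~\ref{lemma:Extension} concludes.

Suppose that $k\neq0$, and let $s$ be the permutation of $Y$ that adds $k$ to the last coordinate. It commutes with $H$. We have $V[Y]=\bigoplus_{w\in Y^-}A_w$, where $A_w\cong V[s^{\pm1}]$ consists of the functions supported on children of $w$. An element $h\in\St_H(w)$ acts on $A_w$ as $s^{h[w]/k}$. Write $m_w$ for the component of $m$ in $A_w$, and let $I_w=\{m_w\mid m\in U\}$. This is a $\Z[s^{\pm1}]$-submodule of $A_w$, and $hI_w=I_{hw}$ for $h\in H$. Put
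\[U_i=\bigoplus_{w\in Y^-}(s-1)^iI_w,\qquad i=0,1,2.\]
Take $a_1$ and $a_2$ from Proposition~\ref{prop:Isolation}, applied to $w_0\in Y^-$. For every $m\in U$,
\[(a_1-1)(a_2-1)m=(s-1)^2m_{w_0}.\]
Since $U$ is $H$-invariant, we obtain $U_2\leq U\leq U_0$.

By Lemma~\ref{lemma:Transport}, choose $h_w\in H$ with $h_ww_0=w$ and $|h_w|_H\leq P(|w|)$. Let $m\in U_i$. It has at most $\|m\|$ non-zero components, and for each of them $h_w^{-1}m_w$ is an element of $(s-1)^iI_{w_0}$ of norm at most $P(\|m\|)$. Corollary~\ref{cor:DO} therefore gives the following.
\begin{itemize}
\item[$(\ast)$] Each $h_w^{-1}m_w$ is a sum of at most $P(\|m\|)$ terms $\pm s^ef$, where $|e|\leq P(\|m\|)$ and $f$ lies in a fixed finite subset of $(s-1)^iI_{w_0}$.
\end{itemize}
A fixed element of $\St_H(w_0)$ acts on $A_{w_0}$ as $s$. Thus $(\ast)$ shows that $U_2$ is tame.

For $i=0,1$, let $V_i=(s-1)^iI_{w_0}/(s-1)^{i+1}I_{w_0}$. This is a finitely generated abelian group on which $\St_H(w_0)$ acts trivially. Hence the map
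\[\theta_i\colon U_i\to V_i[Y^-],\qquad\theta_i(m)(w)=h_w^{-1}m_w+(s-1)^{i+1}I_{w_0},\]
is a homomorphism of $H$-modules, with kernel $U_{i+1}$. By $(\ast)$, we have $\|\theta_i(m)\|\leq P(\|m\|)$. All submodules of $V_i[Y^-]$ are tame by induction. Lemma~\ref{lemma:Extension} now shows first that $U\cap U_1$ is tame, and then that $U$ is.
\end{proof}

\begin{thm}\label{thm:Wreath}
Let $H\leq W_d$ be finitely generated. Then $|g|_H\leq P(\|g\|)$ for all $g\in H$.
\end{thm}
\begin{proof}
We prove this for $g\in\St_H(\Z^j)$ by descending induction on $j$. For $j=d$, the group is trivial. For $j<d$, sending $g$ to the function $u\mapsto g[u]$ on $\Z^j$ is a homomorphism with kernel $\St_H(\Z^{j+1})$, which turns conjugation into the permutation action. Its image $U$ is supported on the finitely many $H$-orbits on which the function of some generator of $H$ is non-zero. So $U$ is tame by Proposition~\ref{prop:Tame}.

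It follows that there is $g'\in\St_H(\Z^j)$ with the same image as $g$ which is a product of at most $P(\|g\|)$ conjugates of elements of a fixed finite set, by conjugators of length at most $P(\|g\|)$. Then $|g'|_H\leq P(\|g\|)$. The element $g'^{-1}g$ lies in $\St_H(\Z^{j+1})$ and has norm at most $P(\|g\|)$ by~\eqref{eq:Estimates}, so the induction hypothesis applies to it.
\end{proof}

\section{Solvable subgroups of $F$}\label{section:Solvable}

It remains to embed a solvable subgroup of $F$ in some $W_d$ with control on the norms. If $h$ is the restriction to an interval $J$ of an element of $F$, let $|h|_J$ be the least length of an element of $F$ with this restriction.

\begin{prop}\label{prop:Embedding}
Let $H\leq F$ be finitely generated and let $J$ be an $H$-invariant compact interval such that the restriction $G=H|_J$ is solvable. Then there is an injective homomorphism $\iota\colon G\to W_d$, for some $d$, with $\|\iota(h)\|\leq P(|h|_J)$ for all $h\in G$.
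\end{prop}
\begin{proof}
We use induction on the derived length of $G$, the trivial group being clear. The set of points moved by $G$ is a finite union of open intervals. Given embeddings in a common $W_d$ for the closures of these intervals, we can place them below distinct vertices of the first level in $W_{d+1}$. We may therefore assume that $J=[p,p']$ and that $G$ has no fixed point in $I=(p,p')$. Let $K$ be the subgroup of elements of $G$ that are trivial near $p$. Taking slopes at $p$ shows that $G/K$ is cyclic.

We first find fixed points of $K$. Let $G_0$ be the last term of the derived series of $G$ with no fixed point in $I$, and let $Z$ be the set of fixed points of $G_0'$ in $I$. This set is non-empty, closed in $I$ and $G$-invariant, and $G_0$ acts on it through an abelian group. For $g\in G_0\cap K$, the set of points of $Z$ moved by $g$ is thus $G_0$-invariant and bounded away from $p$. It must be empty, since otherwise its infimum would be a fixed point of $G_0$ in $I$. So $G_0\cap K$ fixes $Z$ pointwise. In particular, $G_0\not\leq K$. As $G'\leq K$, we conclude that $G_0=G$ and that $K$ fixes $Z$ pointwise.

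Let $\tau\in G$ generate $G/K$. It fixes no point of $Z$. Choose $\zeta\in Z$ and, inverting $\tau$ if necessary, assume that $\tau\zeta>\zeta$. The points $\tau^i\zeta$ tend to $p$ and $p'$ as $i$ tends to $-\infty$ and $+\infty$, because a limit in $I$ would be fixed by $G$. Thus the translates $\tau^iJ_0$ of $J_0=[\zeta,\tau\zeta]$ tile $I$, and $K$ preserves each of them. Elements of $K$ have fixed points accumulating at $p'$, so they are trivial near $p'$ as well.

The group $K$ is generated by the conjugates under $\langle\tau\rangle$ of finitely many elements. Only finitely many of these conjugates act non-trivially on $J_0$. They generate a subgroup $L\leq K$ with $L|_{J_0}=K|_{J_0}$. For $l$ large, $\tau^lL\tau^{-l}$ acts trivially on $J_0$, and then every $g\in L$ agrees on $J_0$ with the commutator $g\tau^lg^{-1}\tau^{-l}$. Hence $K|_{J_0}$ is a quotient of $G'$, and its derived length is less than that of $G$. The induction hypothesis, applied to a finitely generated subgroup of $H$ that restricts to $L$, gives an embedding $\iota_0\colon K|_{J_0}\to W_d$.

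For $h=\tau^jk$ with $k\in K$, let $\iota(h)\in W_d\wr\Z=W_{d+1}$ translate the first level by $j$ and act below the vertex $i$ by $\iota_0\bigl((\tau^{-i}k\tau^i)|_{J_0}\bigr)$. This defines an injective homomorphism.

Let $|h|_J\leq n$. Comparing slopes at $p$ gives $|j|\leq Cn$, so $|k|_J\leq Cn$. If $k\neq1$, the two extreme points of its support lie in $I$, and are breakpoints with denominators at most $2^{Cn}$. Near each of $p$ and $p'$, the map $\tau$ is affine with rational coefficients and slope different from $1$. Hence $p$ and $p'$ are rational, and the support of $k$ is at distance at least $2^{-Cn}$ from both. The intervals $\tau^iJ_0$ approach $p$ and $p'$ at a geometric rate, so $k$ is trivial on $\tau^iJ_0$ unless $|i|\leq Cn$. For these $i$, we have $|(\tau^{-i}k\tau^i)|_{J_0}|_{J_0}\leq Cn$. The bound for $\iota_0$ now gives $\|\iota(h)\|\leq P(n)$.
\end{proof}

\begin{thm}\label{thm:Solvable}
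Let $H$ be a finitely generated solvable subgroup of $F$. Then $\Delta_H$ is bounded by a polynomial.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:Embedding} with $J=[0,1]$, and then Theorem~\ref{thm:Wreath} to $\iota(H)$.
\end{proof}

\begin{cor}\label{cor:Membership}
For every finitely generated solvable subgroup $H\leq F$, there is an algorithm that decides whether a given element of $F$ belongs to $H$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:Solvable}, it is enough to compare an input word of length $n$ with all words of length at most $P(n)$ in the generators of $H$.
\end{proof}

Theorems~\ref{thm:Examples} and~\ref{thm:Solvable} leave the two ends of the range of distortion functions undetermined. A positive answer to the first question below would extend Corollary~\ref{cor:Membership} to all finitely generated subgroups of $F$.

\begin{qu}
Is every finitely generated subgroup of $F$ at most exponentially distorted?
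\end{qu}

\begin{qu}
Does $F$ have a finitely generated subgroup whose distortion is strictly between linear and quadratic?
\end{qu}

\begin{thebibliography}{FGLN24}

\bibitem[BB00]{BradyBridson00}
Noel Brady and Martin~R. Bridson.
\newblock There is only one gap in the isoperimetric spectrum.
\newblock {\em Geom. Funct. Anal.}, 10:1053--1070, 2000.

\bibitem[BBH21]{BBH21}
Collin Bleak, Tara Brough, and Susan Hermiller.
\newblock Determining solubility for finitely generated groups of {PL} homeomorphisms.
\newblock {\em Trans. Amer. Math. Soc.}, 374:6815--6837, 2021.

\bibitem[BCS01]{BCS01}
Jos\'e Burillo, Sean Cleary, and Melanie Stein.
\newblock Metrics and embeddings of generalizations of {T}hompson's group {$F$}.
\newblock {\em Trans. Amer. Math. Soc.}, 353:1677--1689, 2001.

\bibitem[Ble08]{Bleak08}
Collin Bleak.
\newblock An algebraic classification of some solvable groups of homeomorphisms.
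\newblock {\em J. Algebra}, 319:1368--1397, 2008.

\bibitem[Bri05]{Brin05}
Matthew~G. Brin.
\newblock Elementary amenable subgroups of {R}. {T}hompson's group {$F$}.
\newblock {\em Internat. J. Algebra Comput.}, 15:619--642, 2005.

\bibitem[CFP96]{CFP96}
James~W. Cannon, William~J. Floyd, and Walter~R. Parry.
\newblock Introductory notes on {R}ichard {T}hompson's groups.
\newblock {\em Enseign. Math. (2)}, 42:215--256, 1996.

\bibitem[Cle06]{Cleary06}
Sean Cleary.
\newblock Distortion of wreath products in some finitely presented groups.
\newblock {\em Pacific J. Math.}, 228:53--61, 2006.

\bibitem[DO11]{DavisOlshanskii11}
Tara~C. Davis and Alexander~Yu. Olshanskii.
\newblock Subgroup distortion in wreath products of cyclic groups.
\newblock {\em J. Pure Appl. Algebra}, 215:2987--3004, 2011.

\bibitem[FGLN24]{FGLN}
Dominik Francoeur, Rostislav Grigorchuk, Paul-Henry Leemann, and Tatiana Nagnibeda.
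\newblock On the structure of finitely generated subgroups of branch groups, 2024.
\newblock arXiv:2402.15496.

\bibitem[GPS21]{GolanSapir}
Gili Golan~Polak and Mark Sapir.
\newblock On closed subgroups of the {R}. {T}hompson group {$F$}.
\newblock Preprint, 2021.

\bibitem[GS99]{GubaSapir99}
Victor~S. Guba and Mark~V. Sapir.
\newblock On subgroups of {R}. {T}hompson's group {$F$} and other diagram groups.
\newblock {\em Sb. Math.}, 190:1077--1130, 1999.

\bibitem[Nav04]{Navas04}
Andr\'es Navas.
\newblock Quelques groupes moyennables de diff\'eomorphismes de l'intervalle.
\newblock {\em Bol. Soc. Mat. Mexicana (3)}, 10:219--244, 2004.

\bibitem[Ril22]{Riley}
Timothy~R. Riley.
\newblock Exponentially distorted subgroups in wreath products.
\newblock Preprint, 2022.

\end{thebibliography}

\end{document}
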